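\documentclass[10pt]{amsart}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bp}{\boldsymbol{\psi}}
\newcommand{\cc}{\mathsf{c}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Ultraviolet expansion]
{Ultraviolet expansion\\ of the thermodynamic Bethe ansatz
and Y-systems:\\ simply laced case}
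\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The periodicity of Y-systems and the dilogarithm identities
are the two algebraic ingredients in the ultraviolet analysis
of the thermodynamic Bethe ansatz.
Al.~Zamolodchikov predicted that, apart from an explicit bulk term,
the scaling function is a convergent power series in a fractional
power of the system size.
We prove this for every pair of simply laced Dynkin diagrams
and for arbitrary masses.
We also prove that the scaling function is monotone between two
rational central charges, and that the massive and massless flows
are analytic continuations of each other in the coupling constant.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Thermodynamic Bethe ansatz and Y-systems}

Let $X_r$ and $X'_{r'}$ be Dynkin diagrams of type $A$, $D$, or $E$,
with vertex sets $I$, $I'$ and Coxeter numbers $h$, $h'$. Put
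\[
\bI=I\times I',\qquad N=h+h',\qquad \gamma=\pi/h .
\]
The adjacency matrices $M$ and $M'$ act on the two factors of
$\C^{\bI}=\C^I\otimes\C^{I'}$.
Let $\phi$ and $\phi'$ be their positive eigenvectors of length one,
with eigenvalues $2\cos(\pi/h)$ and $2\cos(\pi/h')$.
Scalar functions, products, and inequalities of vectors are taken
componentwise, and $\langle\ ,\ \rangle$ is the standard bilinear form.
Define matrix kernels $G$, $K$ and a function $\Lambda$ by
\[
\int_{\R}G(\theta)e^{\ii x\theta}d\theta=(2\cosh\gamma x-M)^{-1},
\quad K=(M-M')G,
\quad \Lambda(\ep)=\log(1+e^{-\ep}).
\]

Fix nonzero vectors $a,b\in\R_{\ge0}^{I'}$, and put $\ba=\phi\otimes a$,
$\bb=\phi\otimes b$.
For $R>0$, the \emph{thermodynamic Bethe ansatz (TBA) equation} is
\begin{equation}\label{eq:TBA}
\ep(\theta)=R(\ba e^{\theta}+\bb e^{-\theta})+\bigl(K*\Lambda(\ep)\bigr)(\theta).
\end{equation}
A solution is a function $\ep:\R\to\R^{\bI}$ which differs from the
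first term on the right by a bounded function.
Its \emph{scaling function} is
\begin{equation}\label{eq:c}
c(R)=\frac{3R}{\pi^2}\int_{\R}
\bigl\langle \ba e^{\theta}+\bb e^{-\theta},\Lambda(\ep(\theta))\bigr\rangle\,d\theta .
\end{equation}
In physics, $-\pi c(R)/6R$ is the ground state energy of an integrable
field theory on a circle of length $R$.
The case $X'_{r'}=A_1$ describes the $ADE$ scattering theories
\cite{Z1,KM,Z2}.
Vectors $a$, $b$ supported at single vertices give massive and massless
perturbations of coset conformal field theories \cite{Z3,Z4,Ra,RTV,QRT}.
Strictly positive $a$, $b$ with $X_r=A_r$ give the homogeneous
sine-Gordon models \cite{CFKM}.

A solution continues analytically in $\theta$.
Under the shifts of $\theta$ by $\ii\gamma u$, the function $Y=e^{\ep}$
obeys the \emph{Y-system}
\begin{equation}\label{eq:Y}
Y_{ii'}(u-1)Y_{ii'}(u+1)=
\frac{\prod_{j\sim i}(1+Y_{ji'}(u))}{\prod_{j'\sim i'}(1+Y_{ij'}(u)^{-1})},
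\end{equation}
where $\sim$ denotes adjacency.
Two fundamental properties of \eqref{eq:Y} have been established by cluster
algebra methods.
Let $\omega$ and $\omega'$ be the involutions of the two diagrams induced by
$-w_0$, and let
\[
L(x)=-\frac12\int_0^x\Bigl(\frac{\log(1-y)}{y}+\frac{\log y}{1-y}\Bigr)dy
\]
be the Rogers dilogarithm.

\begin{theorem}[Periodicity {\cite{Ke,IIKNS}}; see {\cite[Theorem 2.7]{N}}]
\label{thm:period}
Every positive solution of \eqref{eq:Y} satisfies
$Y_{ii'}(u+N)=Y_{\omega(i)\omega'(i')}(u)$.
\end{theorem}

\begin{theorem}[Dilogarithm identity {\cite[Theorem 1.8]{N}}]
\label{thm:DI}
Every constant positive solution of \eqref{eq:Y} satisfies
\[
\frac{6}{\pi^2}\sum_{(i,i')\in\bI}L\Bigl(\frac{1}{1+Y_{ii'}}\Bigr)
=\frac{rr'h'}{h+h'} .
\]
\end{theorem}

\subsection{Ultraviolet expansion}

Both theorems were conjectured in the study of conformal limits of
integrable models, here the limit $R\to0$.
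In this limit $\ep$ develops a long plateau on which it is nearly constant,
and Theorem \ref{thm:DI} is expected to give the limit of $c(R)$.
Zamolodchikov \cite{Z2} observed that periodicity makes $Y$ a Laurent series
in $e^{h\theta/N}$. He inferred that the corrections to $c(R)$ are powers of
\[
\lambda=R^{2h/N},
\]
as they should be for a perturbation by a field of conformal weight $h'/N$.

We need some notation to state this precisely.
For $J\subset I'$, put
\[
\cc(J)=\sum_{J_0}\frac{r\,r(J_0)\,h(J_0)}{h+h(J_0)},
\]
where $J_0$ runs over the connected components of $J$, and $r(J_0)$, $h(J_0)$
are their ranks and Coxeter numbers.
Let $Z_a,Z_b\subset I'$ be the zero sets of $a$, $b$, and put
\begin{align*}
c_{\mathrm{UV}}&=\cc(I')-\tfrac12\bigl(\cc(Z_a)+\cc(Z_b)\bigr),\\
c_{\mathrm{IR}}&=\tfrac12\bigl(\cc(Z_a)+\cc(Z_b)\bigr)-\cc(Z_a\cap Z_b).
\end{align*}
Let $H=2\cos\gamma-M'$, acting on $\R^{I'}$.
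Let $a^0$ be the orthogonal projection of $a$ to $\ker H$, and let $H^{-1}$
be the inverse of $H$ on $(\ker H)^\perp$, extended by zero.
The \emph{bulk term} is
\begin{equation}\label{eq:bulk}
\mathcal B_{a,b}(R)=-\frac{12\sin\gamma}{\pi h}\langle a,H^{-1}b\rangle R^2
+\frac{12h'}{\pi^2N}\langle a^0,b\rangle R^2\log R .
\end{equation}
The logarithm can occur only if $h'/h$ is an exponent of $X'_{r'}$.

\begin{conjecture}[Ultraviolet expansion \cite{Z1,Z2,KM,Z3,Z4,RTV}]
\label{conj:UV}
There is a power series
$F_{a,b}(\lambda)=c_{\mathrm{UV}}+\sum_{n\ge2}c_n\lambda^n$
with a positive radius of convergence such that, for small $R>0$,
\begin{equation}\label{eq:UV}
c(R)=\mathcal B_{a,b}(R)+F_{a,b}\bigl(R^{2h/N}\bigr).
\end{equation}
\end{conjecture}

The cited papers consider particular diagrams and vectors $a$, $b$, and
support the expansion by formal arguments and numerical computation.
Formula \eqref{eq:bulk} is our uniform expression for the bulk terms.
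Periodicity by itself does not imply the conjecture.
It concerns the dependence on $\theta$ for a fixed $R$, and says nothing
about how the Laurent coefficients depend on $R$.

\begin{example}\label{ex:1}
(i) For $(A_1,A_1)$ and $a=b=\frac12$ one has $\ep=R\cosh\theta$.
This is the free fermion, with $c_{\mathrm{UV}}=\frac12$ and
$\mathcal B=\frac{3}{2\pi^2}R^2\log R$.

(ii) The pair $(E_8,A_1)$ corresponds to the Ising model in a magnetic field.
Here $c_{\mathrm{UV}}=\frac12$ and $\lambda=R^{15/8}$.

(iii) For $(A_1,A_2)$ and $a=(\frac12,0)$ one has $\lambda=R^{4/5}$.
The choice $b=a$ gives the massive tricritical Ising model, with
$(c_{\mathrm{UV}},c_{\mathrm{IR}})=(\frac7{10},0)$ and $\mathcal B=0$.
The choice $b=(0,\frac12)$ gives the massless flow to the Ising model, with
$(c_{\mathrm{UV}},c_{\mathrm{IR}})=(\frac7{10},\frac12)$ and
$\mathcal B=\frac{3}{2\pi}R^2$.
It was found numerically in \cite{Z4} that the two series differ by
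$\lambda\mapsto-\lambda$.
\end{example}

\subsection{Main result}

The following earlier results and ideas enter our proof.

\begin{itemize}
\item[(i)] Zamolodchikov \cite{Z1,Z2} and Klassen--Melzer \cite{KM}
developed the formal picture of two kinks joined by a plateau.
They obtained the central charge from the kinks by a dilogarithm
computation, and the bulk term from a cancellation on the plateau.

\item[(ii)] Fomin--Zelevinsky \cite{FZ} proved periodicity when one diagram
is $A_1$, and Keller \cite{Ke} proved it for all pairs.

\item[(iii)] Nakanishi \cite{N} proved Theorem \ref{thm:DI} by determining
the signs in the tropical Y-system.
These signs will also determine the coefficient of the logarithm in
\eqref{eq:bulk}.

\item[(iv)] Hilfiker--Runkel \cite{HR} proved existence and uniqueness for a
class of TBA equations which includes the case $X'_{r'}=A_1$.
Our contraction argument adapts theirs to pairs by passing to the
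T-system \cite{KNS}.
\end{itemize}

For some pairs the expansion has also been explained, at a physical level of
rigor, through auxiliary differential equations; see for instance
\cite{AMSV}. Our proof uses no such equation.
We know of no earlier proof of Conjecture \ref{conj:UV} beyond the free
fermion.

\begin{theorem}\label{thm:flow}
For every $R>0$, equation \eqref{eq:TBA} has a unique solution.
The function $c(R)$ is real analytic and nonincreasing on $(0,\infty)$.
It tends to $c_{\mathrm{UV}}$ as $R\to0$ and to $c_{\mathrm{IR}}$ as
$R\to\infty$.
\end{theorem}

Our main theorem is the following. Write $\bar b=\omega'b$.

\begin{theorem}\label{thm:main}
Let $(X_r,X'_{r'})$ be any pair of simply laced Dynkin diagrams, and let
$a,b\in\R^{I'}_{\ge0}$ be nonzero.

{\rm(i)} Conjecture \ref{conj:UV} holds.

{\rm(ii)} We have $F_{a,\bar b}(\lambda)=F_{a,b}(-\lambda)$.
In particular, $F_{a,b}$ is even if $\bar b=b$.

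{\rm(iii)} There is a holomorphic function $\mathcal E$ near $0\in\C^2$ such that
\[
\ep(\theta)=\mathcal E\bigl((Re^{\theta})^{h/N},(Re^{-\theta})^{h/N}\bigr)
\]
whenever $Re^{\theta}$ and $Re^{-\theta}$ are both sufficiently small.
\end{theorem}

Combining the two theorems, we obtain the following.

\begin{corollary}
The series $F_{a,b}$ extends to a real analytic function on the whole real line.
With $|\lambda|=R^{2h/N}$, it equals $c-\mathcal B$ for the data $(a,b)$ when
$\lambda>0$, and for the data $(a,\bar b)$ when $\lambda<0$.
Thus the coefficients $c_n$ determine both scaling functions for all $R$.
\end{corollary}

\begin{example}
For the massless flow in Example \ref{ex:1} (iii) we get
\[
c(R)=\tfrac7{10}+c_2R^{8/5}+\tfrac{3}{2\pi}R^2+O(R^{12/5}).
\]
Since $c$ is nonincreasing, $c_2<0$.
The massive model has the same coefficient $c_2$.
\end{example}

\begin{remark}
By uniqueness, $\ep$ is invariant under $\omega$, and also under $\omega'$ if
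$a$ and $b$ are.
Folding $A_{2n}$ therefore gives the same results for tadpole diagrams.
For instance, the scaling function of the Lee--Yang model is one half of that
for $(A_2,A_1)$, and its series converges in powers of $R^{12/5}$.
\end{remark}

\begin{remark}
Our theorems concern the equation \eqref{eq:TBA}.
We do not construct the field theories, and we do not identify the $c_n$ with
the integrals of conformal perturbation theory or decide in general which of
them vanish.
The Y-systems of nonsimply laced quantum affine algebras are not treated.
\end{remark}

Here is the plan.
Section 2 rewrites \eqref{eq:TBA} as a monotone contraction and proves
Theorem \ref{thm:flow}.
Section 3 studies the Y-system in the complex domain.
Section 4 proves Theorem \ref{thm:main}.
Its key step is to find a fixed point equation for the solution in which $R$
enters only through $\lambda$, and does so holomorphically.

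\section{Reformulation by T-systems}

We use the norm $|v|=\max|v_{ii'}|/\phi_i\phi'_{i'}$ on $\C^{\bI}$ and write
$f^{\pm}(\theta)=f(\theta\pm\ii\gamma)$.
The letter $C$ denotes constants which depend only on the diagrams, on $a$, $b$,
and on the number $\mu$ fixed below.

\subsection{Kernels}

For $0<m<h$, the positive function
\[
G_m(\theta)=\frac{\sinh((h-m)\theta)}{2\gamma\sin(\gamma m)\sinh(h\theta)}
\]
has Fourier transform $(2\cosh\gamma x-2\cos\gamma m)^{-1}$.
The eigenvalues of $M$ are $2\cos\gamma m$, where $m$ runs over the exponents
of $X_r$.
Hence $G=\sum_mG_m\Pi_m$, where the $\Pi_m$ are the spectral projections and
$\Pi_1=\phi\phi^{\mathsf T}$.
Put $s=G_{h/2}$, so that $\int s=\frac12$.
These formulas give the following facts.

\begin{itemize}
\item[(G1)] $G$ is even, symmetric, and meromorphic, and $G^++G^-=MG$.
Its poles lie in $\ii\gamma(\mathbb Z\setminus\{0\})$, and the residue at
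$\pm\ii\gamma$ is $\pm1/2\pi\ii$.
\item[(G2)] $|G(\theta)|\le Ce^{-|\Re\theta|}$ if $|\Im\theta|\le\frac34\gamma$
or $|\Re\theta|\ge1$.
Moreover $e^\theta G(\theta)\to\Pi_1/(2\gamma\sin\gamma)$ as
$\Re\theta\to+\infty$.
\item[(G3)] For bounded $\ell$, the function $t=G*\ell$ is the unique bounded
solution of $t=s*(Mt+\ell)$.
\end{itemize}

Put $\mu_0=\min(1,h/h')$ and $\kappa=\cos\gamma\mu_0\in[0,1)$.
Then $M$ and $M'$ have norm at most $2\kappa$.
For bounded functions $d,p\ge0$, iteration gives
\begin{equation}\label{eq:gronwall}
d\le s*(2\kappa d+p)\quad\Longrightarrow\quad d\le G_{\mu_0}*p,
\end{equation}
and $G_{\mu_0}(\theta)\le Ce^{-\mu_0|\theta|}$.
We fix $\mu$ with $h/N<\mu<\mu_0$.

\subsection{Existence and comparison}

For a measurable function $E:\R\to[0,\infty]^{\bI}$, consider
\begin{equation}\label{eq:T}
t=s*\log\bigl(e^{Mt}+e^{M't-E}\bigr).
\end{equation}
This is an integral form of the T-system.

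\begin{proposition}\label{prop:T}
{\rm(i)} Equation \eqref{eq:T} has a unique bounded real solution $t_E$.
Put $\ep_E=E+(M-M')t_E$ and $\Lambda_E=\Lambda(\ep_E)$, with
$\Lambda(\infty)=0$.
Then $t_E=G*\Lambda_E$.
If $E$ is finite, $\ep_E$ is the unique real solution of
$\ep=E+K*\Lambda(\ep)$ with $\ep-E$ bounded.

{\rm(ii)} If $E\ge\tilde E$, then $0\le t_E\le t_{\tilde E}$.
Uniformly in $E$, the functions $t_E$ and $t_E'$ are bounded and
$\Lambda_E\le Ce^{-E}$.

{\rm(iii)} We have
$|t_E-t_{\tilde E}|\le C\,G_{\mu_0}*|e^{-E}-e^{-\tilde E}|$.
\end{proposition}

\begin{proof}
The function $\log(e^x+e^y)$ is increasing in $x$ and $y$, and is
$1$-Lipschitz for the maximum norm.
So the right side of \eqref{eq:T} is a contraction in $t$ with constant $\kappa$.
It preserves the order in $t$ and reverses the order in $E$.
Iteration from $t=0$ gives $t_E$ and the inequalities in (ii).
The uniform bounds follow by taking $\tilde E=0$ and using $s'\in L^1$.

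Equation \eqref{eq:T} can be written as
$t=s*\bigl(Mt+\Lambda(E+(M-M')t)\bigr)$, so (G3) gives the rest of (i).
Finally, $d=|t_E-t_{\tilde E}|$ satisfies the hypothesis of
\eqref{eq:gronwall} with $p=C|e^{-E}-e^{-\tilde E}|$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\nu:\R\to[0,1]^{\bI}$ be measurable.
For every $p\in L^\infty(\R,\C^{\bI})$, the equation $\xi+K*(\nu\xi)=p$ has a
unique bounded solution, and
\[
|\xi|\le|p|+C\,G_{\mu_0}*|p| ,
\]
with $C$ independent of $\nu$.
The same holds for the equation restricted to a half-line.
\end{lemma}

\begin{proof}
Put $\tau=G*(\nu\xi)$. By (G3), the equation is equivalent to
\[
\xi=p-(M-M')\tau,\qquad
\tau=s*\bigl((1-\nu)M\tau+\nu M'\tau+\nu p\bigr).
\]
The second equation is a contraction, and \eqref{eq:gronwall} applies to
$d=|\tau|$.
For a half-line, extend $\nu$ and $p$ by zero.
\end{proof}

\subsection{Kinks}

For $J\subset I'$, let $E^J$ be $0$ on $I\times J$ and $\infty$ elsewhere.
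By uniqueness the corresponding solution is constant in $\theta$, and
$(2-M)t=\Lambda$.
On $I\times J$ we thus have $(2-M)\ep=(M-M')\Lambda$, while $\Lambda=0$
outside $I\times J$.
This says that $e^{\ep}$ is a constant solution of the Y-system for each
component of $J$.
By Theorem \ref{thm:DI},
\begin{equation}\label{eq:const}
\sum_{\mathbf i\in I\times J}L\Bigl(\frac1{1+e^{\ep_{\mathbf i}}}\Bigr)
=\frac{\pi^2}{6}\cc(J).
\end{equation}
We denote the solution for $J=I'$ by $t^*$, $\ep^*$, $\Lambda^*$.

The next computation is the standard one \cite{Z1,KM}.
Proposition \ref{prop:T} supplies its justification.

\begin{proposition}\label{prop:kink}
For $E=\ba e^\theta+E^J$, we have
\[
\frac6{\pi^2}\int_{\R}e^\theta\langle\ba,\Lambda_E\rangle\,d\theta
=\cc(J)-\cc(J\cap Z_a).
\]
\end{proposition}

\begin{proof}
We omit the subscript $E$ and sum only over $I\times J$.
Comparison with translates shows that $t$ is nonincreasing, so $t'\in L^1$.
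By Proposition \ref{prop:T} (iii), the limits of $t$ at $-\infty$ and
$+\infty$ are the constant solutions for $J$ and $J\cap Z_a$.
We have $|\Lambda'_{\mathbf i}|\le Ce^{-E_{\mathbf i}}(E_{\mathbf i}+|t'|)$,
so all the integrals below converge absolutely.

Since $K$ is even and symmetric,
$\int\langle K*\Lambda',\Lambda\rangle=\int\langle K*\Lambda,\Lambda'\rangle$.
Using $\ep=E+K*\Lambda$ and integrating by parts, we get
\[
\int\bigl(\langle\ep',\Lambda\rangle-\langle\ep,\Lambda'\rangle\bigr)
=\int\bigl(\langle E',\Lambda\rangle-\langle E,\Lambda'\rangle\bigr)
=2\int\langle E,\Lambda\rangle .
\]
In each component,
$\Lambda\,d\ep-\ep\,d\Lambda=-2\,dL\bigl(1/(1+e^{\ep})\bigr)$.
Now apply \eqref{eq:const}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flow}}

Existence and uniqueness follow from Proposition \ref{prop:T}.
From now on we translate $\theta$ by $\log R$ and use
\[
E_R(\theta)=\ba e^{\theta}+R^2\bb e^{-\theta}\qquad(R\ge0),
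\]
with solution $t_R$, $\ep_R$, $\Lambda_R$.
The solution of \eqref{eq:TBA} is $\ep_R(\theta+\log R)$, and $\ep_0$ is a kink.
We have $c=\frac12(c_++c_-)$, where
\begin{equation}\label{eq:cplus}
c_+(R)=\frac6{\pi^2}\int_{\R}e^\theta\langle\ba,\Lambda_R\rangle\,d\theta
\end{equation}
and $c_-$ is obtained by exchanging $a$ and $b$.
It suffices to study $c_+$.

\emph{Limits.}
As $R\to0$ or $R\to\infty$, the function $E_R$ tends pointwise to
$\ba e^\theta+E^J$ with $J=I'$ or $J=Z_b$, respectively.
Proposition \ref{prop:T}, dominated convergence, and Proposition
\ref{prop:kink} give
\[
c_+(0)=\cc(I')-\cc(Z_a),\qquad c_+(\infty)=\cc(Z_b)-\cc(Z_a\cap Z_b).
\]
For later use, note that $|e^{-E_R}-e^{-E_0}|\le C(R^2e^{-\theta})^\mu$. Hence
\begin{equation}\label{eq:rate}
|t_R-t_0|\le C(R^2e^{-\theta})^{\mu},\qquad
|(\Lambda_R-\Lambda_0)_{\mathbf i}|
\le Ce^{-\ba_{\mathbf i}e^\theta}(R^2e^{-\theta})^{\mu}.
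\end{equation}
Since $h/N<\mu<1$, it follows that
\begin{equation}\label{eq:olambda}
c_+(R)=c_+(0)+o(\lambda)\qquad(R\to0).
\end{equation}

\emph{Monotonicity.}
We have $\langle\ba,t_R\rangle=G_1*\langle\ba,\Lambda_R\rangle$ and
$e^\theta G_1(\theta-y)\le Ce^y$. By dominated convergence,
\[
c_+(R)=\frac{12\gamma\sin\gamma}{\pi^2}
\lim_{\theta\to+\infty}e^\theta\langle\ba,t_R(\theta)\rangle .
\]
The right side is nonincreasing in $R$ by Proposition \ref{prop:T} (ii).

\emph{Analyticity.}
Fix $R>0$ and put $\nu=1/(1+e^{\ep_R})$.
If $R^2$ is replaced by $R^2(1+\zeta)$, the solution becomes
$\ep_R+\zeta R^2\bb e^{-\theta}+\xi$, where
\[
\xi=K*\log\Bigl(1+\nu\bigl(\exp(-\zeta R^2\bb e^{-\theta}-\xi)-1\bigr)\Bigr).
\]
Since $\nu\le Ce^{-E_R}$, the logarithm is a holomorphic $L^\infty$-valued
function of $(\zeta,\xi)$ near $0$.
Its components are bounded by those of $Ce^{-E_R/2}$.
Lemma \ref{lem:linear} and the implicit function theorem give a solution
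$\xi$ which is holomorphic in $\zeta$ and real for real $\zeta$.
So \eqref{eq:cplus} is analytic in $\zeta$. \qed

\section{Y-system in the complex domain}

Put $\Phi(\ep)=M\ep+(M-M')\Lambda(\ep)$.
This is holomorphic where all $|\Im\ep_{\mathbf i}|<\pi$.
For $Y=e^\ep$, the Y-system \eqref{eq:Y} reads
\begin{equation}\label{eq:Yadd}
\ep(u+1)+\ep(u-1)=\Phi(\ep(u)).
\end{equation}
Let $\sigma$ be the involution of $\C^{\bI}$ given by $(\omega,\omega')$.
It commutes with $M$ and $M'$, fixes $\ep^*$, and sends $\bb$ to
$\phi\otimes\bar b$.

\subsection{Green's formula}

If $\ell$ is bounded on $\R$, then $G*\ell$ is holomorphic for
$|\Im\theta|<\gamma$.
Suppose that $\ell$ is also analytic near a real point $\theta$.
Moving the contour above or below $\theta$ continues $G*\ell$ to
neighborhoods of $\theta\pm\ii\gamma$.
By (G1) and the residue theorem, near $\theta$ we have
\begin{equation}\label{eq:res}
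(G*\ell)^++(G*\ell)^-=M(G*\ell)+\ell .
\end{equation}

Apply this to $\ell=\Lambda_R$, and note that $E_R^++E_R^-=ME_R$.
We find that $\ep_R$ is holomorphic near the closed strip
$|\Im\theta|\le\gamma$, and that $\ep_R^++\ep_R^-=\Phi(\ep_R)$ on $\R$.
Moreover $\ep_R-E_R$ is bounded on this strip.
Indeed, $\Lambda_R$ is bounded and Lipschitz by Proposition \ref{prop:T} (ii),
and we may subtract the constant $\Lambda_R(\Re\theta)$ in the integral for
$(G*\Lambda_R)(\theta)$.

For vector functions $g$, $w$ and a real number $y$, define
\[
W_y(g,w)=\int_y^{y+\ii\gamma}
\bigl(\langle g^-,w\rangle-\langle g,w^-\rangle\bigr)\,d\theta .
\]
It involves only the values on the segment $y+\ii[-\gamma,\gamma]$.

\begin{lemma}\label{lem:green}
Let $g$ be holomorphic on a left half-plane containing $y$, with $g^++g^-=Mg$.
Suppose that $e^{-\theta}g(\theta)\to g_\infty$ uniformly as
$\Re\theta\to-\infty$. Then
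\[
\int_{-\infty}^{y}\langle g,(M-M')\Lambda_R\rangle\,d\theta
=W_y(g,\ep_R)-2\gamma\sin\gamma\;R^2\langle g_\infty,\bb\rangle .
\]
\end{lemma}

\begin{proof}
Differentiation in $y$ gives
\[
\frac{d}{dy}W_y(g,\ep_R)
=\langle g,\ep_R^++\ep_R^-\rangle-\langle g^++g^-,\ep_R\rangle
=\langle g,(M-M')\Lambda_R\rangle .
\]
As $\Re\theta\to-\infty$ in the strip, $\ep_R=R^2\bb e^{-\theta}+O(1)$.
So $W_y(g,\ep_R)$ tends to
$\ii\gamma(e^{-\ii\gamma}-e^{\ii\gamma})R^2\langle g_\infty,\bb\rangle$
as $y\to-\infty$.
\end{proof}

\subsection{Continuation to a cylinder}

Let $y\in\R$.
Consider pairs $(f,\ell)$, where $\ell\in L^\infty(\R,\C^{\bI})$ and $f$ is a
bounded holomorphic solution of $f^++f^-=Mf$ on the rectangle
$|\Re\theta-y|<3$, $|\Im\theta|<2\gamma$. Put
\[
\|(f,\ell)\|_y=\sup|f|+\int_{\R}e^{-|\theta-y|}|\ell(\theta)|\,d\theta .
\]

\begin{definition}
The pair $(f,\ell)$ is \emph{admissible at $y$} if
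$\|(f,\ell-\Lambda^*)\|_y<\delta$ and the function $\ep=f+K*\ell$ satisfies
$\ell=\Lambda(\ep)$ on the interval $(y-3,y+3)$.
Here $\delta>0$ is the constant in the next lemma.
\end{definition}

For example, $(0,\Lambda^*)$ is admissible and gives $\ep=\ep^*$.

\begin{lemma}\label{lem:cyl}
There is $\delta>0$, independent of $y$, with the following properties.

{\rm(i)} For every admissible pair, $\ep$ extends holomorphically to the
vertical strip $|\Re\theta-y|<1$. There it satisfies
\[
\ep^++\ep^-=\Phi(\ep),\qquad \ep(\theta+\ii N\gamma)=\sigma\ep(\theta).
\]

{\rm(ii)} For two admissible pairs,
$|\ep-\tilde\ep|\le C\|(f-\tilde f,\ell-\tilde\ell)\|_y$ on this strip.

{\rm(iii)} If an admissible pair depends holomorphically on parameters, then so
does the extension.
\end{lemma}

\begin{proof}
We extend $\ep$ in three steps.

By (G2), $\ep-\ep^*=f+K*(\ell-\Lambda^*)$ is holomorphic and $O(\delta)$ for
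$|\Re\theta-y|<3$, $|\Im\theta|\le\frac34\gamma$.
For small $\delta$, the function $\ell=\Lambda(\ep)$ therefore extends to this
rectangle, with $\ell-\Lambda^*=O(\delta)$.

Next, move the part of the contour over $[y-2,y+2]$ to the height
$\pm\gamma/2$, joining it to $\R$ by vertical segments.
By (G2), this extends $\ep$ to $|\Re\theta-y|<1$, $|\Im\theta|\le\frac54\gamma$,
again with $\ep-\ep^*=O(\delta)$.
By \eqref{eq:res}, we have $\ep^++\ep^-=\Phi(\ep)$ for $|\Im\theta|<\gamma/4$.

Finally, consider the map $\mathsf m(p,q)=(q,\Phi(q)-p)$.
It is holomorphic near its fixed point $(\ep^*,\ep^*)$.
Theorem \ref{thm:period} says that $\mathsf m^N=\sigma\times\sigma$ at real
points, so the same holds near the fixed point.
Hence all iterates of $\mathsf m$ are defined and uniformly Lipschitz on one
neighborhood of it.
Apply them to $(\ep^-(\theta),\ep(\theta))$ for
$-\gamma/4<\Im\theta<5\gamma/4$.
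The results agree on the overlaps by the second step, and give the extension
in (i).

Each step is holomorphic in parameters.
The same estimates, applied to the difference of two pairs, give (ii).
\end{proof}

In the variable
\[
z=e^{h\theta/N},
\]
the extension is a single-valued function on an annulus, and
$\ep(-z)=\sigma\ep(z)$.

\subsection{A tropical sum rule}

The following lemma is needed only when $\ker H\ne0$.
In that case $h'$ is a multiple of $h$.

\begin{lemma}\label{lem:sum}
Let $0\neq\psi\in\ker H$ and $\bp=\phi\otimes\psi$.
Every real solution of \eqref{eq:Yadd}, and every complex solution near
$\ep^*$, satisfies
\[
\sum_{u=0}^{2N-1}e^{\ii\gamma u}\langle\bp,\Lambda(\ep(u))\rangle
=-\frac{h'}{N}\sum_{u=0}^{2N-1}e^{\ii\gamma u}\langle\bp,\ep(u)\rangle .
\]
\end{lemma}

\begin{proof}
By analyticity in the initial values, it suffices to treat real solutions.
The Y-system splits into two subsystems according to the parity of
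$(\mathbf i,u)$.
Each is a specialization of the coefficients $y_{\mathbf i}(u)$ in \cite{N},
for a suitable bipartite decomposition of $I$.

We recall two facts from there.
First, by \cite[Lemma 4.2]{N}, the $F$-polynomials have period $2N$, and
\[
y=[y]_{\mathrm T}\,\frac{F(u)^{M}}{F(u)^{M'}},\qquad
1+y=[1+y]_{\mathrm T}\,\frac{F(u-1)F(u+1)}{F(u)^{M'}} .
\]
Here $y=y(u)$, the bracket is the tropical evaluation, and
$F^M=\exp(M\log F)$.
Second, by \cite[Proposition 3.2]{N} and Theorem \ref{thm:period}, the monomial
$[y_{\mathbf i}(u)]_{\mathrm T}$ is positive if
$u\in\{0,\dots,h'-1\}+N\mathbb Z$, and negative otherwise.
Accordingly, $[1+y]_{\mathrm T}$ is $1$ or $[y]_{\mathrm T}$.

Let $\chi(u)$ be the indicator function of $\{0,\dots,h'-1\}+N\mathbb Z$.
Taking logarithms and combining the two subsystems, we obtain $2N$-periodic
sequences $\eta(u),f(u)\in\R^{\bI}$ with
\begin{align*}
\ep(u)&=\eta(u)+(M-M')f(u),\\
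\Lambda(\ep(u))&=-\chi(u)\eta(u)+f(u+1)+f(u-1)-Mf(u).
\end{align*}
Now $M\bp=M'\bp=2\cos\gamma\,\bp$. The first equation and \eqref{eq:Yadd} give
\[
\langle\bp,\eta(u)\rangle=\langle\bp,\ep(u)\rangle
=\alpha e^{\ii\gamma u}+\beta e^{-\ii\gamma u}
\]
for some $\alpha$, $\beta$.
Since $e^{2\ii N\gamma}=1$, the terms involving $f$ contribute nothing to the
left side of the lemma.
The sum of $e^{2\ii\gamma u}$ over $h$ consecutive integers is zero, and $h$
divides both $h'$ and $N$.
So the left side is $-2h'\beta$, while the sum on the right is $2N\beta$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

On the plateau we split $\ep_R$ into its positive and negative powers of $z$.
We then recover each part from the other by solving a TBA equation on a
half-line.
The scheme is modeled on the Schwarz alternating method, and $\lambda$ plays
the role of the parameter which smooths a node $z_+z_-=0$.

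\subsection{The plateau}

Let $y\in\R$ and $\eta=\max(e^y,R^2e^{-y})$.
Then $|E_R(\theta)|\le C\eta\,e^{|\Re\theta-y|}$.
For $\eta\le1$, Proposition \ref{prop:T} (iii) gives
$|\Lambda_R-\Lambda^*|\le C\eta^\mu e^{\mu|\theta-y|}$ on $\R$, and so
\[
\|(E_R,\Lambda_R-\Lambda^*)\|_y\le C\eta^\mu .
\]
Fix $\theta_1<0$ such that the right side is less than $\delta/2$ whenever
$\eta\le e^{\theta_1}$, also with $a$ and $b$ exchanged.
By Lemma \ref{lem:cyl}, for small $R>0$ the function $\ep_R$ is holomorphic in
$z$ on the annulus
\[
2\log R-\theta_1-1<\Re\theta<\theta_1+1 .
\]
Likewise, $\ep_0$ is holomorphic on the disc $\Re\theta<\theta_1+1$, and takes
the value $\ep^*$ at $z=0$.

Let $\tilde\ep_R$ be the solution with $a$ and $b$ exchanged.
For $R>0$, uniqueness gives $\tilde\ep_R(\theta)=\ep_R(2\log R-\theta)$.
This reflection is $z\mapsto\lambda/z$.

Put $\rho=e^{h\theta_1/N}$.
Let $\mathcal A$ and $\mathcal H$ be the Banach spaces of bounded holomorphic
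$\C^{\bI}$-valued functions of $z$ on the annulus $|\Re\theta-\theta_1|<1$ and
on the disc $|z|<\rho$, respectively.
By Cauchy's estimates,
\[
\Bigl[\sum_{n\in\mathbb Z}w_nz^n\Bigr]_+=\frac{w_0}{2}+\sum_{n>0}w_nz^n
\]
defines a bounded map $\mathcal A\to\mathcal H$.
Put $P^R=[\ep_R]_+$ and $Q^R=[\tilde\ep_R]_+$. Then
\begin{equation}\label{eq:split}
\ep_R=P^R(z)+Q^R(\lambda/z),\qquad
\tilde\ep_R=Q^R(z)+P^R(\lambda/z)
\end{equation}
for $\lambda/\rho<|z|<\rho$.
Since $P^0(0)=Q^0(0)=\ep^*/2$, this also holds for $R=0$.
By \eqref{eq:rate} and Lemma \ref{lem:cyl} (ii),
\begin{equation}\label{eq:conv}
(P^R,Q^R)\to(P^0,Q^0)\quad\text{in }\mathcal H^2\qquad(R\to0).
\end{equation}

\subsection{The half-line problem}

Let $\theta_0<\theta_1-4$.
It will be chosen below, and the constants $C$ do not depend on it.
Let $\mathcal D$ be the Banach space of bounded holomorphic
$\C^{\bI}$-valued functions on the rectangle
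\[
D=\{\theta_0-2<\Re\theta<\theta_0+1,\ |\Im\theta|<2\gamma\}.
\]
For $w\in\mathcal D$ and $\Re\theta\ge\theta_0$, define $f_w(\theta)$ by
\[
\langle v,f_w(\theta)\rangle=W_{\theta_0-1}\bigl(G(\theta-\cdot)v,\,w\bigr)
\qquad(v\in\C^{\bI}).
\]
By (G1) and (G2), $f_w$ is holomorphic, $f_w^++f_w^-=Mf_w$, and
\begin{equation}\label{eq:fw}
|f_w(\theta)|\le Ce^{\theta_0-\Re\theta}\|w\| .
\end{equation}

For $w$ near $\ep_0|_D$, consider the following equation for a function $\ep$
on $[\theta_0,\infty)$:
\begin{equation}\label{eq:half}
\ep=\ba e^\theta+f_w+K*\ell,\qquad
\ell=\begin{cases}
0&\text{on }(-\infty,\theta_0-1),\\
\Lambda(w)&\text{on }[\theta_0-1,\theta_0),\\
\Lambda(\ep)&\text{on }[\theta_0,\infty).
\end{cases}
\end{equation}
Neither $R$ nor $b$ occurs in it.
Nevertheless, for small $R\ge0$, it is solved by $\ep=\ep_R$ when $w=\ep_R|_D$.
Indeed, Lemma \ref{lem:green} with $g=G(\theta-\cdot)v$, together with (G2), gives
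\[
f_w(\theta)=R^2\bb e^{-\theta}
+\int_{-\infty}^{\theta_0-1}K(\theta-y)\Lambda_R(y)\,dy .
\]
This is how we remove the term $R^2=\lambda^{N/h}$, which in general is not
holomorphic in $\lambda$.

\begin{proposition}\label{prop:half}
Suppose that $\theta_1-\theta_0$ is sufficiently large.
For $w$ near $\ep_0|_D$, equation \eqref{eq:half} has a unique solution
$\ep=\ep_0+\xi_a(w)$ with $\xi_a(w)$ small in $L^\infty[\theta_0,\infty)$.
This solution extends to an element $S_a(w)\in\mathcal A$, which satisfies
$S_a(w)(-z)=\sigma S_a(w)(z)$.
The maps $\xi_a$ and $S_a$ are holomorphic, and the derivative of $S_a$ at
$\ep_0|_D$ has norm at most $Ce^{-\mu(\theta_1-\theta_0)}$.
\end{proposition}

\begin{proof}
Put $\nu=1/(1+e^{\ep_0})$. Then
\[
\Lambda(\ep_0+\xi)=\Lambda_0+\log\bigl(1+\nu(e^{-\xi}-1)\bigr)
\]
is holomorphic in $\xi\in L^\infty$ near $0$.
So \eqref{eq:half} is a holomorphic equation in $(w,\xi)$.
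Its linearization at $(\ep_0|_D,0)$ is
\[
\dot\xi+K*(\nu\dot\xi)=p\quad\text{on }[\theta_0,\infty),
\]
where $p$ is linear in $\dot w$, and
$|p|\le Ce^{\theta_0-\theta}\|\dot w\|$ by \eqref{eq:fw} and (G2).
Lemma \ref{lem:linear} and the implicit function theorem give $\xi_a$, and
\begin{equation}\label{eq:decay}
|\dot\xi(\theta)|\le Ce^{-\mu(\theta-\theta_0)}\|\dot w\| .
\end{equation}

Now consider the pair $(\ba e^\theta+f_w,\ell)$.
For $w=\ep_0|_D$, it differs from $(E_0,\Lambda_0)$ by at most
$Ce^{\theta_0-\theta_1}$ in the norm $\|\ \|_{\theta_1}$.
Hence it is admissible at $\theta_1$ if $\theta_1-\theta_0$ is large, and it
remains admissible for nearby $w$.
Lemma \ref{lem:cyl} gives the holomorphic map $S_a$.
By \eqref{eq:fw} and \eqref{eq:decay}, the derivative of the pair in the
direction $\dot w$ has norm at most $Ce^{-\mu(\theta_1-\theta_0)}\|\dot w\|$.
Lemma \ref{lem:cyl} (ii) transfers this bound to $S_a$.
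\end{proof}

Exchanging $a$ and $b$, we get the maps $\xi_b$ and $S_b$ near $\tilde\ep_0|_D$.

\subsection{Gluing}

For small $\lambda\in\C$ and $(P,Q)\in\mathcal H^2$ near $(P^0,Q^0)$, define
elements of $\mathcal D$ by
\begin{equation}\label{eq:data}
w=P(z)+Q(\lambda/z),\qquad \tilde w=Q(z)+P(\lambda/z),
\end{equation}
and put
\[
\mathcal F(\lambda;P,Q)=\bigl([S_a(w)]_+,\,[S_b(\tilde w)]_+\bigr)\in\mathcal H^2 .
\]
This map is holomorphic in all its arguments.

At $\lambda=0$, the point $(P^0,Q^0)$ is fixed.
By Proposition \ref{prop:half}, the derivative of $\mathcal F$ with respect to
$(P,Q)$ at this point has norm at most $Ce^{-\mu(\theta_1-\theta_0)}$.
We now fix $\theta_0$ so that this number is less than $1$.
By the implicit function theorem, for small $\lambda\in\C$ there is a unique
fixed point $(P_\lambda,Q_\lambda)$ near $(P^0,Q^0)$, and it is holomorphic in
$\lambda$.
Let $w_\lambda$, $\tilde w_\lambda$ be the corresponding functions
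\eqref{eq:data}.

\begin{proposition}\label{prop:glue}
{\rm(i)} For small $R>0$ and $\lambda=R^{2h/N}$, we have
$(P^R,Q^R)=(P_\lambda,Q_\lambda)$, and on $[\theta_0,\infty)$,
\[
\ep_R=\ep_0+\xi_a(w_\lambda),\qquad
\tilde\ep_R=\tilde\ep_0+\xi_b(\tilde w_\lambda).
\]

{\rm(ii)} If $b$ is replaced by $\bar b$, then
$(P_\lambda,Q_\lambda,w_\lambda,\tilde w_\lambda)$ is replaced by
$(P_{-\lambda},\sigma Q_{-\lambda},w_{-\lambda},\sigma\tilde w_{-\lambda})$.
\end{proposition}

\begin{proof}
(i) By \eqref{eq:split}, the functions \eqref{eq:data} attached to
$(\lambda;P^R,Q^R)$ are $\ep_R|_D$ and $\tilde\ep_R|_D$.
By \eqref{eq:conv}, they tend to $\ep_0|_D$ and $\tilde\ep_0|_D$ as $R\to0$.
By \eqref{eq:rate}, $\ep_R-\ep_0\to0$ uniformly on $[\theta_0,\infty)$.
So $\ep_R$ is the solution of \eqref{eq:half} given by Proposition
\ref{prop:half}, and $S_a(\ep_R|_D)=\ep_R$.
The same holds for $\tilde\ep_R$.
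Thus $(P^R,Q^R)$ is a fixed point of $\mathcal F(\lambda;\cdot)$.
By \eqref{eq:conv} and local uniqueness, it equals $(P_\lambda,Q_\lambda)$.

(ii) A fixed point $(P,Q)$ satisfies $P(-z)=\sigma P(z)$ and
$Q(-z)=\sigma Q(z)$, by Proposition \ref{prop:half}.
So replacing $(\lambda;P,Q)$ by $(-\lambda;P,\sigma Q)$ leaves $w$ unchanged
and replaces $\tilde w$ by $\sigma\tilde w$.
By symmetry, $S_{\bar b}(\sigma\tilde w)=\sigma S_b(\tilde w)$.
Hence $(P,\sigma Q)$ is the fixed point for $(a,\bar b)$ at $-\lambda$.
\end{proof}

The function
\[
\mathcal E(z_+,z_-)=P_{z_+z_-}(z_+)+Q_{z_+z_-}(z_-)
\]
is holomorphic near $0$, and $\ep_R=\mathcal E(z,\lambda/z)$.
This proves Theorem \ref{thm:main} (iii).
We also have
\begin{equation}\label{eq:sym}
\mathcal E(-z_+,-z_-)=\sigma\mathcal E(z_+,z_-),\qquad
\mathcal E_{a,\bar b}(z_+,z_-)=\mathcal E_{a,b}(z_+,-z_-).
\end{equation}

\subsection{Evaluation of the scaling function}

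Choose $\theta_2<\theta_0$ such that $\mathcal E$ and $\Lambda(\mathcal E)$ are
holomorphic near the closed bidisc of radius $\rho_2=e^{h\theta_2/N}$.
By Proposition \ref{prop:glue} and \eqref{eq:split}, the restrictions of
$\ep_R-\ep_0$ and $\tilde\ep_R-\tilde\ep_0$ to $[\theta_2,\infty)$ extend to
holomorphic $L^\infty$-valued functions of $\lambda$ near $0$.

Put $\ba^0=\phi\otimes a^0$, and split \eqref{eq:cplus} as
$\frac{\pi^2}{6}c_+=J_1+J_2+J_3$, where
\begin{gather*}
J_1=\int_{\theta_2}^\infty e^\theta\langle\ba,\Lambda_R\rangle\,d\theta,\qquad
J_2=\int_{-\infty}^{\theta_2}e^\theta\langle\ba-\ba^0,\Lambda_R\rangle\,d\theta,\\
J_3=\int_{-\infty}^{\theta_2}e^\theta\langle\ba^0,\Lambda_R\rangle\,d\theta .
\end{gather*}
Call a quantity \emph{regular} if it is holomorphic in $\lambda$ near $0$, and
replacing $b$ by $\bar b$ has the same effect on it as replacing $\lambda$ by
$-\lambda$.

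\emph{The term $J_1$.}
For small bounded $\xi$, the $\mathbf i$-th component of $\Lambda(\ep_0+\xi)$
is $O(e^{-\ba_{\mathbf i}e^\theta})$.
So $J_1$ is holomorphic in $\lambda$, and it is regular by Proposition
\ref{prop:glue} (ii).

\emph{The term $J_2$.}
The function $g=e^\theta\phi\otimes H^{-1}a$ satisfies $g^++g^-=Mg$ and
$(M-M')g=e^\theta(\ba-\ba^0)$.
Lemma \ref{lem:green} gives
\begin{equation}\label{eq:J2}
J_2=W_{\theta_2}(g,\ep_R)-2\gamma\sin\gamma\,\langle a,H^{-1}b\rangle R^2 .
\end{equation}
The first term is regular by \eqref{eq:sym}, since
$\ep_R=\mathcal E(z,\lambda/z)$ on the segment.

\emph{The term $J_3$.}
We may assume $a^0\ne0$.
Then $k=N/h$ is an integer, $e^\theta=z^k$, and $R^2=\lambda^k$.
For $\psi\in\ker H$ and $\bp=\phi\otimes\psi$, we have $K\bp=0$. Therefore
\begin{equation}\label{eq:casimir}
\langle\bp,\ep_R\rangle=\langle\psi,a\rangle z^k+\langle\psi,b\rangle R^2z^{-k}.
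\end{equation}
This holds for all $a$ and $b$.
Comparing it with $\ep_R(-z)=\sigma\ep_R(z)$, we get $\sigma\bp=(-1)^k\bp$.
In particular, $\sigma\ba^0=(-1)^k\ba^0$.

The part of $J_3$ over $\theta\le2\log R-\theta_2$ equals
\[
\lambda^k\int_{\theta_2}^\infty e^{-\theta}
\langle\ba^0,\Lambda(\tilde\ep_R)\rangle\,d\theta .
\]
It is regular, by Proposition \ref{prop:glue} (ii) and
$\sigma\ba^0=(-1)^k\ba^0$.

For the remaining part, write
\[
\langle\ba^0,\Lambda(\mathcal E(z_+,z_-))\rangle
=\sum_{j,l\ge0}\varphi_{jl}z_+^jz_-^l .
\]
Since $d\theta=k\,dz/z$, integration over $\lambda/\rho_2\le z\le\rho_2$ gives
\begin{equation}\label{eq:middle}
k\sum_{l\ne j+k}\varphi_{jl}\,
\frac{\lambda^l\rho_2^{\,j+k-l}-\lambda^{j+k}\rho_2^{\,l-j-k}}{j+k-l}
+k\,\varphi(\lambda)\bigl(2\log\rho_2-\log\lambda\bigr),
\end{equation}
where $\varphi(\lambda)=\sum_j\varphi_{j,j+k}\lambda^{j+k}$.
Both series converge absolutely for $|\lambda|\le\rho_2^2$.
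By \eqref{eq:sym}, $\varphi_{jl}=0$ unless $l\equiv j+k\pmod 2$, and replacing
$b$ by $\bar b$ multiplies $\varphi_{jl}$ by $(-1)^l$.
So \eqref{eq:middle} is regular apart from the term
$-k\varphi(\lambda)\log\lambda$.

Now $\varphi(\lambda)$ is the coefficient of $z^{-k}$ in the Laurent series of
$\langle\ba^0,\Lambda(\ep_R)\rangle$.
Apply Lemma \ref{lem:sum} with $\psi=a^0$ to the solution
$u\mapsto\ep_R(\theta+\ii\gamma u)$.
Multiply by $e^\theta$ and integrate over $0\le\Im\theta\le\gamma$.
The two sums become integrals over a full circle in the $z$-plane, and
\eqref{eq:casimir} gives
\[
\varphi(\lambda)=-\frac{h'}{N}\langle a^0,b\rangle R^2 .
\]
Since $k\log\lambda=2\log R$, we obtain
\begin{equation}\label{eq:J3}
J_3=\frac{2h'}{N}\langle a^0,b\rangle R^2\log R+(\text{regular}).
\end{equation}

Combining \eqref{eq:J2} and \eqref{eq:J3} with $\gamma=\pi/h$, we find
\[
c_+(R)=\mathcal B_{a,b}(R)+F^+_{a,b}(\lambda),
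\]
where $F^+_{a,b}$ is holomorphic near $0$ and
$F^+_{a,\bar b}(\lambda)=F^+_{a,b}(-\lambda)$.
Since $\mathcal B_{a,b}=o(\lambda)$, \eqref{eq:olambda} shows that $F^+_{a,b}$
has constant term $\cc(I')-\cc(Z_a)$ and no linear term.

The bulk term is symmetric in $a$ and $b$.
So \eqref{eq:UV} holds with $F_{a,b}=\frac12(F^+_{a,b}+F^+_{b,a})$, whose
constant term is $c_{\mathrm{UV}}$.
Finally, applying $\sigma$ to the TBA equation gives
$F^+_{\bar b,a}(\lambda)=F^+_{b,\bar a}(\lambda)=F^+_{b,a}(-\lambda)$.
This proves parts (i) and (ii) of Theorem \ref{thm:main}. \qed

\end{document}
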